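\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\U{{\mathcal U}}
\def\cO{{\mathcal O}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\hofib}{hofib}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Removing multiple points of immersions]{Removing multiple points of immersions\\ in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f:V^n\looparrowright M^m$ be an immersion of a closed manifold. Salikhov found a bordism obstruction to removing the $k$-fold points of $f$ by a regular homotopy, and showed that it is complete for $(k+1)(n+1)\le km$. We give a complete obstruction whenever $m-n\ge3$, by proving that the Taylor tower of the space of immersions without $k$-fold points converges at an explicit rate. For $k\ge3$ and $m-n\ge3$ we deduce that the bordism obstruction alone is complete, and that all its representatives can be realized, as soon as $(k+1)n+2\le km$.
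\end{abstract}
\maketitle

\section{Introduction}
Fix an integer $k\ge2$, a closed smooth manifold $V^n$, and a smooth manifold $M^m$ without boundary. An immersion $V\looparrowright M$ is a {\it $k$-immersion} if no $k$ distinct points have the same image. The Smale--Hirsch theorem \cite{Hir} reduces the classification of immersions to homotopy theory. We look for a similar reduction of the next question: is a given immersion $f$ regularly homotopic to a $k$-immersion? Throughout,
$$c=m-n,\qquad p=kn-(k-1)m$$
are the codimension and the dimension of the manifold of $k$-fold points of a generic immersion. Thus $km-(k+1)n=c-p$.

For $k=2$, Haefliger \cite{Hae} and Hatcher and Quinn \cite{HQ} extended Whitney's trick \cite{Wh} to the range $p\le c-3$. In 2002 Salikhov \cite{Sa} defined a bordism class $b(f)$ for every $k$. He proved that for $p\le c-k-1$ each representative of $b(f)$ is the $k$-fold point manifold of an immersion regularly homotopic to $f$. Mabillard and Wagner \cite{MW1,MW2} and Skopenkov \cite{Sk} reached $p\le c-3$ in the related problem for maps of complexes to Euclidean space, and \cite{AMSW} adds the case $p=0$, $c=2$, $k\ge3$. In all these ranges a generic map has no $(k+1)$-fold points.

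For $k=2$ that restriction was removed by Goodwillie, Klein and Weiss \cite{We,GW,GK}: the Taylor tower of the space of embeddings converges if $c\ge3$. Their proof uses isotopy extension, concordance theory and surgery. For $k\ge3$ the analogue of isotopy extension fails even for finite sets. Schreiner, \v Sar\v cevi\'c and Voli\'c \cite{SSV} raised the question of convergence for $k$-immersions, studied the stages up to the $k$-th, and predicted a connection with Salikhov's work. For $M=\R^m$, Arone and \v Sar\v cevi\'c \cite{AS} estimated the low layers of this tower and all layers of its homological version. As far as we know, convergence has remained open for every $k\ge3$.

We prove it for all $k$ and all $c\ge3$. For open $U\subset V$, let $G(U)$ be the space of regular homotopies from $f|_U$ to $k$-immersions. Let $T_rG(V)$ be the homotopy limit of the $G(U)$, where $U$ runs over the unions of at most $r$ disjoint open balls. This space is assembled from configuration spaces of at most $r$ points in $V$ and in $M$. Our main result (Theorem~\ref{conv}) says that
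$$G(V)\to T_rG(V)\quad\text{is}\quad\bigl((r-k+1)(c-2)-p-1\bigr)\text{-connected.}$$
It answers the question with no upper bound on $p$.

\begin{cor}\label{complete}
Let $c\ge3$, and choose $r\ge k$ with $(r-k+1)(c-2)>p$. Then $f$ is regularly homotopic to a $k$-immersion if and only if $T_rG(V)\ne\emptyset$.
\end{cor}

Our second result (Theorem~\ref{real}) is Salikhov's realization theorem, for arbitrary $M$, under the hypothesis
\begin{equation}\label{range}
c\ge3\quad\text{and}\quad
\begin{cases}(k+1)n+2\le km&\text{if }k\ge3,\\ 3n+3\le2m&\text{if }k=2.\end{cases}
\end{equation}
For $k\ge3$ the inequality reads $p\le c-2$. This exceeds the bound of \cite{Sa} by $k-1$, and the metastable bound of \cite{MW2,Sk} by one. It extends Corollaries 1.1 and 1.3 of \cite{Sa} as follows; the first of them required $c>k$.

\begin{cor}\label{zero}
Let $V^{(k-1)c}$ be connected, $M^{kc}$ simply connected, and $c\ge3$. Count the $k$-fold points of a generic immersion $f$ with signs if $V$ is orientable and $c$ is even, and modulo $2$ otherwise. They can be removed by a regular homotopy if and only if the count is zero.
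\end{cor}

\begin{cor}\label{top}
Assume \eqref{range}. Suppose that $f$ is joined to a map without $k$-fold points by a continuous homotopy whose track $V\times[0,1]\to M\times[0,1]$ is locally injective. Then $f$ is regularly homotopic to a $k$-immersion.
\end{cor}

Everything rests on a disjunction theorem (Theorem~\ref{disj}), whose proof has two parts. The first stops a regular homotopy at a time depending on the point of $V$, so that points whose tracks meet are stopped together. The second counts the dimensions of the configurations that survive when this is done for several parameters in turn. Deforming by an amount that depends on the point is the idea of Zeeman's sunny collapsing \cite{Ze}, which Goodwillie \cite{G1} used for multiple disjunction of concordances. Treating one variable at a time is familiar from the Gromov--Eliashberg removal of singularities, see \cite{Sz}. Our bookkeeping was suggested by the witness trees of Moser and Tardos \cite{MT}.

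For $k=2$ our estimates are those of \cite{GK,GW}, and only the proof of disjunction is new. We do not treat $c\le2$, and for $k\ge3$ we do not claim that the rate of convergence is optimal.

\section{Local case: attaching handles}
From here on we allow boundaries; they are needed only to realize a nonempty manifold in Theorem~\ref{real}. So $V$ is compact, $c\ge3$, and $f:V\looparrowright M$ is {\it neat}: it is transversal to $\partial M$ and $f^{-1}(\partial M)=\partial V$. We assume that $f|_{\partial V}$ has no $k$-fold points. Put $I=[0,1]$.

For open $U\supset\partial V$, let $\Imm(U)$ be the space of neat immersions $U\looparrowright M$ that agree with $f$ near $\partial V$. Let $\Imm_k(U)$ be the subspace of $k$-immersions. As in \cite{We}, such spaces are formed from smooth families. For compact $K\subset V$ put
$$\U(K)=\{g\in\Imm(V)\mid g|_K\text{ has no $k$-fold points}\}.$$

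A contravariant diagram $\mathcal X$ on the subsets of $\{1,\dots,r\}$ is a {\it $\kappa$-cartesian cube} if the map from $\mathcal X(\{1,\dots,r\})$ to the homotopy limit of the other vertices is $\kappa$-connected. A $0$-connected map is one that is onto on $\pi_0$.

Let $P\subset V$ be a compact submanifold of codimension zero which is a neighborhood of $\partial V$. Let $Q_1,\dots,Q_r\subset V$, $r\ge2$, be disjoint handles attached to $P$, of indices $q_1,\dots,q_r$. Write $Q_S=\bigcup_{j\in S}Q_j$.

\begin{thm}\label{disj}
The cube $S\mapsto\U(P\cup Q_S)$ is $\kappa$-cartesian, where
$$\kappa=2k-1-m+\sum_{j=1}^r(m-2-q_j).$$
\end{thm}

\section{Global case: removing the $k$-fold points}
\subsection{Taylor tower}
Let $\cO$ be the poset of open sets $U$ with $\partial V\subset U\subset V$. Let $\cO_r\subset\cO$ consist of the disjoint unions of an open collar of $\partial V$ and at most $r$ open balls. Let $\Phi$ be a contravariant functor from $\cO$ to spaces that takes isotopy equivalences to weak equivalences. Weiss \cite{We} defines
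$$T_r\Phi(U)=\holim_{U'\in\cO_r,\ U'\subset U}\Phi(U').$$
Our examples are $\Imm$, $\Imm_k$, and $G(U)=\hofib_{f|_U}\bigl(\Imm_k(U)\to\Imm(U)\bigr)$. We use four standard facts.
\begin{itemize}
\item[(T1)] $T_r$ commutes with homotopy fibers. If $\Phi$ is polynomial of degree $\le r$, then $\Phi\simeq T_r\Phi$. The functor $\Imm$ is polynomial of degree $\le1$ \cite[2.3, 4.1, 5.1]{We}.
\item[(T2)] Let $\rho>n$. Suppose that for every $P$ and every collection of at least two handles as above, the cube $S\mapsto\Phi(\Int(P\cup Q_S))$ is $(a+\sum(\rho-q_j))$-cartesian. Then $\Phi(V)\to T_r\Phi(V)$ is $(a+(r+1)(\rho-n))$-connected for all $r\ge1$ \cite[Theorem 2.3]{GW}.
\item[(T3)] If these cubes are $\kappa$-cartesian when $P$ is a collar and there are $r$ handles, all of index $0$, then $T_r\Phi(V)\to T_{r-1}\Phi(V)$ is $(\kappa-rn)$-connected \cite[\S\S8--9]{We}.
\item[(T4)] Let $\mathcal B$ be the space of $k$-element subsets of $V-\partial V$. ``Near infinity'' will mean near the unordered $k$-tuples with a repeated entry or an entry in $\partial V$. Take a fibration over $\mathcal B$ with a section near infinity. Let $\Gamma(U)$ be the space of sections over the subsets of $U$ that agree with the given one near infinity. Then $\Gamma$ is polynomial of degree $\le k$ and is contractible on $\cO_{k-1}$. On a collar together with $k$ balls, evaluation at the set of centers is an equivalence to the fiber \cite[\S7]{We}.
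\end{itemize}
For the versions with boundary see \cite[\S10]{We} and \cite[\S5]{GW}; the induction proving (T2) is then run on handles attached to a collar. In \cite{GW} each $Q_j$ may consist of several handles. Such a cube is a composite of cubes with single handles, so it satisfies the same estimate \cite[1.8]{G2}. These papers also ask that $\Phi$ turn increasing unions into homotopy limits. This can be arranged without changing $\Phi$ on interiors of compact submanifolds, see \cite[\S2.2]{AS}.

\begin{thm}\label{conv}
Let $c\ge3$ and $r\ge1$. The maps
$$G(V)\to T_rG(V)\qquad\text{and}\qquad\Imm_k(V)\to T_r\Imm_k(V)$$
are $\bigl((r-k+1)(c-2)-p-1\bigr)$-connected. If $r=k\ge3$, they are $(c-p-2)$-connected.
\end{thm}

\subsection{Bordism class}
We recall the invariant of \cite[\S3]{Sa}. A point of $E_k$ consists of a set $S\in\mathcal B$, a point $y\in M-\partial M$, and a path in $M-\partial M$ from $f(x)$ to $y$ for each $x\in S$. (Salikhov uses a map of a simplex in place of $k$ paths, which gives the same homotopy type.) Let $\xi$ be the stable bundle over $E_k$ with fiber $\bigoplus_{x\in S}(\nu_f)_x\oplus(\nu_M)_y$. Here $\nu_f$ is the normal bundle of $f$, and $\nu_M$ is the stable normal bundle of $M$. The group $\Omega_p(E_k;\xi)$ consists of the bordism classes of closed manifolds $N^p$ with a map $\gamma:N\to E_k$ and a stable isomorphism $\omega:\nu_N\cong\gamma^*\xi$.

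Call $f$ {\it $k$-transversal} if its $k$-th power is transversal to the diagonal of $M^k$ on $k$-tuples of distinct points. The sets $S\in\mathcal B$ on which $f$ is constant then form the closed {\it $k$-fold manifold} of $f$. Constant paths map it to $E_k$, and its normal bundle in $M$ is $\bigoplus_{x\in S}(\nu_f)_x$. So it has a class $b(f)\in\Omega_p(E_k;\xi)$. A regular homotopy identifies the groups of its two ends and preserves this class \cite[Theorem 3.1]{Sa}. Hence $b(f)$ is defined for every $f$.

\begin{thm}\label{real}
Let $V$ and $M$ have no boundary, and assume \eqref{range}. For every representative $(N,\gamma,\omega)$ of $b(f)$, the immersion $f$ is regularly homotopic to a $k$-transversal immersion whose $k$-fold manifold is $N$. In particular, $f$ is regularly homotopic to a $k$-immersion if and only if $b(f)=0$.
\end{thm}

\section{Proofs of Corollaries}
\begin{proof}[Proof of Corollary~\ref{complete}]
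By Theorem~\ref{conv}, the map $G(V)\to T_rG(V)$ is onto on $\pi_0$. So one space is empty exactly when the other is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zero}]
Here $p=0$, so \eqref{range} holds. The space $E_k$ is connected, and $\xi$ is orientable exactly when $V$ is orientable and $c$ is even. This is shown in the proof of \cite[Corollary 1.1]{Sa}, without use of the hypothesis $c>k$. Hence $\Omega_0(E_k;\xi)$ is $\Z$ in that case and $\Z_2$ otherwise, and $b(f)$ is the stated count. Apply Theorem~\ref{real}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{top}]
By compactness, distinct points with the same image stay a fixed distance apart during the homotopy. So its $k$-th power is a $k$-disjoint homotopy in the sense of \cite{Sa}, and $b(f)=0$ by \cite[Theorem 3.1]{Sa}. Apply Theorem~\ref{real}.
\end{proof}

\section{Proofs of Theorems}
Fix Riemannian metrics. A {\it family} over a compact manifold with corners $Z$ is a smooth map $g:V\times Z\to M$ with all $g_w=g(\cdot,w)$ in $\Imm(V)$. Two families are {\it close} if they and their first derivatives along $V$ are uniformly close. Nothing is required of the derivatives along $Z$. Close families are joined by a short geodesic homotopy through families.

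A {\it $k$-tuple of $g$} in a compact set $R\subset V\times Z$ is a sequence $(x_1,w),\dots,(x_k,w)$ of distinct points of $R$ with the same image. Immersions close to those of $g$ are injective on balls of a uniform radius. Therefore:
\begin{itemize}
\item[(O)] The $k$-tuples of $g$ in $R$ form a compact set. The $k$-tuples in $R$ of a sufficiently close family lie in any prescribed neighborhood of this set.
\end{itemize}
We shall also use the following consequence.
\begin{itemize}
\item[(C)] Let $K_0\subset K$ be compact. Suppose that $K$ can be moved into any neighborhood of $K_0$ by an isotopy of $V$ which is fixed near $\partial V$ and at all times maps $K$ into $K$ and $K_0$ into $K_0$. Then $\U(K)\subset\U(K_0)$ is a weak equivalence.
\end{itemize}
Indeed, by (O) a family in $\U(K_0)$ has no $k$-fold points on some neighborhood of $K_0$, and we precompose it with the isotopy.

The boundary is handled as follows. Given an initial family, choose a closed collar $M_0$ of $\partial M$, with $f$ transversal to its inner boundary. Take it so thin that $V_0=f^{-1}(M_0)$ misses the handles, and that all members of the family equal $f$ on $V_0$ and map $V-V_0$ into $M-M_0$. All families constructed from the initial one will keep these properties. General position, by which we mean multijet transversality \cite{GG}, is applied only over $V-V_0$. If there is no boundary, $V_0=\emptyset$.

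\begin{lem}\label{stair}
Let $g$ be a family over $I\times Z$, and put $L=n+\dim Z+1$. There are families $h$ arbitrarily close to $g$ with the following properties.
\begin{enumerate}
\item The map $x\mapsto h(x,s(x),w)$ is an immersion for every smooth $s:V\to I$ and every $w\in Z$.
\item There is $\delta>0$ such that $h(x,s,w)\ne h(y,s',w)$ whenever $|s-s'|<\delta$ and $0<\operatorname{dist}(x,y)<\delta$.
\item There are no $w\in Z$ and distinct $x_0,\dots,x_L\in V-V_0$ such that the tracks $h(x_{i-1}\times I\times w)$ and $h(x_i\times I\times w)$ meet for all $i=1,\dots,L$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h'$ be a family over $Z$. Let $v$ be a compactly supported vector field on $M-\partial M$, with flow $\phi^a$. Let $\beta:V\times Z\to\R$ be smooth and zero over $V_0$. Suppose that $v(h'(x,w))\notin dh'_w(T_xV)$ for all $(x,w)\in\operatorname{supp}\beta$. We call the homotopy $\phi^{s\beta(x,w)}(h'(x,w))$, $s\in I$, a {\it move}.

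First we approximate $g$ by a sequence of moves. Since $n<m$, each point of $\overline{V-V_0}\times I\times Z$ has a neighborhood which $g$ maps into a chart with no coordinate vector tangent to the corresponding sheets. Choose finitely many such neighborhoods, and a partition of unity $\rho_1,\dots,\rho_J$ on $V\times Z$ whose supports are small compared with a Lebesgue number. Then subdivide $I$ finely. For consecutive division points $s_0,s_1$, write $g_{s_1}=\exp_{g_{s_0}}u$ and consider the families
$$\exp_{g_{s_0}}\bigl((\rho_1+\dots+\rho_i)u\bigr),\qquad i=0,\dots,J.$$
Two consecutive ones differ only on the support of one $\rho_i$. Pass from one to the next in a chart, changing the $m$ coordinates linearly, one at a time. As the mesh tends to zero, all intermediate families become arbitrarily close to $g_{s_0}$. So for a fine subdivision each change of a coordinate is a move, with $v$ a cut-off coordinate field. Perform these moves smoothly in disjoint closed subintervals of $(s_0,s_1)$. This gives $h$.

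Every sufficiently short time interval meets at most one move. So the map in (1) is locally $x\mapsto\phi^{a(x)}(h'(x,w))$, where $a$ vanishes wherever $\beta$ does. Its derivative $d\phi^{a}\circ(dh'_w+v\,da)$ is injective. This proves (1).

If (2) fails, then for one of the moves there are solutions of $\phi^a(h'(x,w))=h'(y,w)$ with $x\ne y$, $a\to0$, and with $(x,w)$ and $(y,w)$ tending to one point. If this point lies outside $\operatorname{supp}\beta$, then eventually $a=0$, which is impossible since $h'_w$ is an immersion. If it lies in $\operatorname{supp}\beta$, then $(x,a)\mapsto\phi^a(h'(x,w))$ is an immersion near it, and we again have a contradiction.

Finally, $h(x,s,w)=\Psi_{x,s,w}(h(x,0,w))$, where the diffeomorphisms $\Psi_{x,s,w}$ of $M$ are composites of the flows. Keep them fixed and perturb the initial family $h(\cdot,0,\cdot)$. The moves remain moves, so (1) and (2) still hold. The $L$ coincidences in (3) express the initial values at $x_1,\dots,x_L$ through the one at $x_0$. They are therefore $Lm$ independent equations, on $(L+1)n+2L+\dim Z$ unknowns. As $n+\dim Z-L(c-2)<0$, a generic initial family admits no solution.
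\end{proof}

Let $R\subset V\times I\times Z$ be compact, with projection $\bar R\subset V\times Z$. Points $(x,w),(y,w)\in\bar R$ are {\it $h$-adjacent} if $h(x,s,w)=h(y,s',w)$ for some $(x,s,w),(y,s',w)\in R$.

\begin{lem}\label{stop}
Let $g$ and $L$ be as in Lemma~\ref{stair}, let $A\subset\bar R$ be compact, and let $\eps>0$. There are a family $h$, which is $\eps$-close to $g$ and satisfies Lemma~\ref{stair}, and a smooth function $\tau:V\times Z\to I$, with the following properties.
\begin{enumerate}
\item $\tau=1$ on $A$. Each point of $\bar R$ where $\tau\ne0$ is within $\eps$ of a point joined to $A$ by at most $L$ successive $h$-adjacencies.
\item Let $\psi:I\to I$ be affine and let $x_1,\dots,x_k$ be distinct. If the points $(x_i,\psi(\tau(x_i,w)),w)$ lie in $R$ and have the same image under $h$, then they are within $\eps$ of a $k$-tuple of $g$ in $R$.
\end{enumerate}
\end{lem}

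\begin{proof}
By Lemma~\ref{stair} and (O), choose $h$ so that its $k$-tuples in $R$ are within $\eps/2$ of those of $g$. Adjacency is a closed, reflexive and symmetric relation on $\bar R$. A shortest chain of adjacencies has length at most $L$. Over $V-V_0$ this follows from Lemma~\ref{stair}(3). Points over $V_0$ are adjacent only to each other, and there the relation is transitive.

Hence the equivalence relation generated by adjacency is closed, and the quotient of $\bar R$ is compact Hausdorff. Let $A^*\subset\bar R$ be the set of points at distance at least $\eps$ from the saturation of $A$. Urysohn's lemma gives a continuous $\tau_0:\bar R\to I$ which is constant on classes, equals $1$ on $A$, and equals $0$ on $A^*$. For any $\eta>0$ there is a smooth $\tau:V\times Z\to I$ with the same values on $A\cup A^*$ and with $|\tau-\tau_0|<\eta$ on $\bar R$. It satisfies (1).

In (2) the points $(x_i,w)$ are pairwise adjacent, so the $k$ times differ by less than $2\eta$. If $2\eta<\delta$, the $x_i$ are at least $\delta$ apart by Lemma~\ref{stair}(2). Any limit of such sequences of points, as $\eta\to0$, is thus a $k$-tuple of $h$ in $R$. Since $R$ is compact, (2) holds for small $\eta$.
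\end{proof}

\begin{proof}[Proof of Theorem~\ref{disj}]
{\it Step 1: reformulation.}
Write $Q_j=D^{q_j}\times D^{n-q_j}$, let $C_j=D^{q_j}\times0$ be its core, and put $Y=P\cup\bigcup_jC_j$. Let $A'_j\subset A_j$ be the open balls of radii $1/4$ and $1/2$ about the center of $Q_j$. Put
$$Y_S=Y-\bigcup_{j\notin S}A_j,\qquad Y'_S=Y-\bigcup_{j\notin S}A'_j.$$
Apply (C) with $K_0=P\cup\bigcup_{j\in S}C_j$. For $K=P\cup Q_S$, squeeze the handles towards their cores. For $K=Y_S$ or $Y'_S$, push the punctured cores radially towards $P$. It follows that the cube in the theorem is equivalent to $S\mapsto\U(Y_S)$, and that each inclusion $\U(Y'_S)\subset\U(Y_S)$ is a weak equivalence.

Consider the maps $I^r\to\Imm(V)$ that send each $t$ into $\U(Y_{\{j\mid t_j=1\}})$. They form a space equivalent to $\U(Y)$. The same kind of maps on $\{t\mid\min_jt_j=0\}$ form the homotopy limit of the other vertices. We must show that restriction is $\kappa$-connected.

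Fix $d$ with $0\le d\le\kappa$, and let
$$B=\{(t,z)\in I^r\times D^d\mid\min\nolimits_jt_j=0\text{ or }z\in\partial D^d\}.$$
For $0\le j\le r$, let $R_j$ be the set of $(x,t,z)\in Y\times I^r\times D^d$ such that
$$x\in A_i\Rightarrow t_i=1\quad(i\le j),\qquad x\in A'_i\Rightarrow t_i=1\quad(i>j).$$
These sets are compact, and $R_0\supset\dots\supset R_r$. A relative homotopy class of degree $d$ of the restriction map can be represented in the cube $\U(Y'_S)$. The representative is a map $B\to\Imm(V)$. As $B$ is a retract of $I^r\times D^d$, we can extend this map, and by (O) we can smooth it. We get a family $F$ over $I^r\times D^d$ with no $k$-tuples in $R_0$ over $B$. It suffices to prove the following.
\begin{itemize}
\item[($*$)] $F$ is homotopic, through families with no $k$-tuples in $R_r$ over $B$, to a family with no $k$-tuples in $R_r$ at all.
\end{itemize}

\smallskip
{\it Step 2: the limit sets.}
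The {\it $j$-tail} of a point $\zeta=(x,t,z)$ is $(t_{j+1},\dots,t_r,z)$. For $1\le j\le r$, choose a smooth function $\alpha_j$ of $x$ and the $j$-tail, positive for $x\in\overline{A'_j}$ and negative for $x\notin A_j$. Perturb $F$ and the $\alpha_j$ into general position; Step~4 says exactly what is needed. Put
$$H_j=\{\zeta\mid\alpha_j(\zeta)\le0\text{ or }t_j(\zeta)=1\},\qquad L=n+r+d.$$

Define $X_0\supset\dots\supset X_r$ as follows. Let $X_0=R_0$. A point $\zeta\in X_{j-1}\cap H_j$ belongs to $X_j$ if $t_j(\zeta)=0$, or if there are points
$$\zeta=\zeta_0,\ \eta_1,\zeta_1,\ \dots,\ \eta_l,\zeta_l\in X_{j-1}\cap H_j,\qquad0\le l\le L,$$
all with the same $j$-tail, such that
\begin{equation}\label{chain}
x(\zeta_{i-1})=x(\eta_i),\quad F(\eta_i)=F(\zeta_i)\quad(1\le i\le l),\qquad\alpha_j(\zeta_l)\ge0.
\end{equation}
Since $l$ is bounded, each $X_j$ is compact.

\smallskip
{\it Step 3: the deformation.}
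We claim that for each $j$ and each $\eps>0$ there are a family $F_j$ and a continuous map $\theta_j:R_j\to R_0$, preserving $x$ and the $j$-tail, such that:
\begin{itemize}
\item[(a)] $F_j$ is homotopic to $F$ through families with no $k$-tuples in $R_j$ over $B$;
\item[(b)] $\operatorname{dist}(F_j,F\theta_j)<\eps$ on $R_j$;
\item[(c)] $\theta_j$ takes each $k$-tuple of $F_j$ in $R_j$ to within $\eps$ of a $k$-tuple of $F$ in $R_0$;
\item[(d)] $\theta_j(R_j)$ lies in the $\eps$-neighborhood of $X_j$.
\end{itemize}
For $j=0$ take $F$ and the identity. For $j>0$, take $F_{j-1}$ and $\theta_{j-1}$ for a small $\eps'<\eps/2$. Write the parameters as $(s,w)$, where $s=t_j$ and $w\in Z=I^{r-1}\times D^d$ collects the others. Apply Lemma~\ref{stop}, with a still smaller $\eps''$, to
$$g=F_{j-1},\qquad R=R_{j-1}\cap H_j,\qquad A=\{(x,w)\in\bar R\mid\alpha_j\ge0\}.$$
With the resulting $h$ and $\tau$, put
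$$\sigma_\lambda(x,s,w)=\bigl(x,\ s(1-\lambda+\lambda\tau(x,w)),\ w\bigr),\qquad\lambda\in I.$$
Then $\sigma_\lambda(R_j)\subset R$. Indeed, the conditions with $i\ne j$ do not involve $s$. The conditions on $s$ apply only where $\alpha_j>0$. At such a point of $R_j$ we have $x\in A_j$, so $s=1$, and also $\tau=1$. Moreover, $\sigma_\lambda$ maps $V\times B$ into itself. By Lemma~\ref{stair}(1), each $h\sigma_\lambda$ is a family of immersions. Define
$$F_j=h\sigma_1,\qquad\theta_j=\theta_{j-1}\sigma_1.$$

By Lemma~\ref{stop}(2), $\sigma_\lambda$ takes each $k$-tuple of $h\sigma_\lambda$ in $R_j$ to within $\eps''$ of a $k$-tuple of $F_{j-1}$ in $R_{j-1}$. The latter lie at a positive distance from $V\times B$. So for small $\eps''$, the short homotopy from $F_{j-1}$ to $h$, followed by $h\sigma_\lambda$, proves (a). Since $\theta_{j-1}$ is uniformly continuous, we also get (c). Property (b) is immediate.

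Suppose that (d) fails along a sequence of choices with $\eps',\eps''\to0$. Take offending points $\theta_j(x,s,w)$ converging to some $\zeta\notin X_j$. The maps $\theta_{j-1}$ preserve $x$, $t_j$ and the $j$-tail. So by (d) for $j-1$, every limit of points of $\theta_{j-1}(R)$ lies in $X_{j-1}\cap H_j$. In particular $\zeta$ does. If $\tau(x,w)=0$ infinitely often, then $t_j(\zeta)=0$, and $\zeta\in X_j$. Otherwise, after passing to a subsequence, Lemma~\ref{stop}(1) gives chains of a fixed number $l\le L$ of adjacencies, which start within $\eps''$ of $(x,w)$ and end in $A$. Apply $\theta_{j-1}$ to the $2l$ points of $R$ that realize these adjacencies, and pass to limits. On $R$ the maps $h$ and $F\theta_{j-1}$ differ by less than $\eps'+\eps''$. Hence the limits have the $j$-tail of $\zeta$ and satisfy \eqref{chain}. Again $\zeta\in X_j$, a contradiction. This proves the claim.

If ($*$) fails, then $F_r$ has a $k$-tuple in $R_r$ for every $\eps$. By (c), (d) and (O), the family $F$ then has a $k$-tuple in $X_r$. We show that this is impossible.

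\smallskip
{\it Step 4: the dimension count.}
A {\it $j$-seed} is a point of $R_0\cap H_j$ with $\alpha_j\ge0$. A $j$-seed has $x\in Y\cap A_j\subset C_j$, and it satisfies $t_j=1$ or $\alpha_j=0$. Call a finite set $\Lambda\subset R_0$ {\it connected} if any two of its points are joined by a sequence in $\Lambda$ whose consecutive terms have the same $x$ or the same image under $F$.

Every $\zeta\in X_j$ lies in a finite connected set $\Lambda_j(\zeta)$ such that:
\begin{itemize}
\item[(i)] all its points have the same $j$-tail;
\item[(ii)] each of its points other than $\zeta$ shares its image with another of its points;
\item[(iii)] if $\eta$ is one of its points, $i\le j$ and $t_i(\eta)\ne0$, then it contains an $i$-seed with the same $i$-tail as $\eta$.
\end{itemize}
To see this, put $\Lambda_0(\zeta)=\{\zeta\}$. If $t_j(\zeta)=0$, put $\Lambda_j(\zeta)=\Lambda_{j-1}(\zeta)$; by (i), all its points have $t_j=0$. Otherwise take a shortest sequence \eqref{chain}. In it $\eta_i\ne\zeta_i$, since an equal pair could be deleted. Its last term is a $j$-seed. The union of the sets $\Lambda_{j-1}$ of all its terms has the required properties.

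Now suppose that $F$ has a $k$-tuple in $X_r$, and let $\Lambda$ be the union of the sets $\Lambda_r$ of its $k$ points. Then $\Lambda$ is connected, and $z$ is constant on it. The $k$-tuple does not lie over $B$, so all its coordinates $t_j$ are nonzero. By (iii), $\Lambda$ contains a $j$-seed for every $j$. Put
$$v=|x(\Lambda)|,\qquad u=|F(\Lambda)|,\qquad e=|\Lambda|-u.$$
The set $\Lambda$ is the edge set of a connected bipartite multigraph on $x(\Lambda)\sqcup F(\Lambda)$, so $|\Lambda|\ge v+u-1$. Also $x(\Lambda)$ meets each of the disjoint cores $C_j$. Hence
\begin{equation}\label{ve}
r\le v\le e+1.
\end{equation}
By (ii), each image is taken at least twice, and one is taken at least $k$ times. So $|\Lambda|\ge2u+k-2$, that is, $|\Lambda|\le2e-k+2$. Let $a_j$ be the number of distinct $j$-tails in $\Lambda$. Then $a_r=1$. The points of the $k$-tuple have the same $0$-tail, so
\begin{equation}\label{tails}
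a_0-1\le|\Lambda|-k\le2(e-k+1).
\end{equation}

The set $\Lambda$ is described by the following unknowns.
\begin{itemize}
\item The point $z$ gives $d$ coordinates.
\item The $v$ points of $V$, of which one lies on each core, give $nv-\sum(n-q_j)$.
\item Each $(j-1)$-tail is a $j$-tail preceded by one number $t_j$. These numbers give $a_0+\dots+a_{r-1}$.
\end{itemize}
They satisfy the following equations.
\begin{itemize}
\item The coincidences of images give $me$ equations.
\item By (iii), for each $j\ge1$ and each $j$-tail, some point of $\Lambda$ with this tail satisfies $t_j=0$, $t_j=1$ or $\alpha_j=0$. Choosing one such equation for each tail gives $a_1+\dots+a_r$ equations.
\end{itemize}
The equations $t_j=0$ and $t_j=1$ fix different coordinates. For each $j$, the equations $\alpha_j=0$ concern distinct points of the domain of $\alpha_j$, because the $j$-tails differ. The coincidences concern the values of $F$ at distinct points. So, for generic $(F,\alpha_1,\dots,\alpha_r)$, the equations are transversal on the manifold of configurations of any given combinatorial type. There are countably many types, and this is the general position required in Step~2.

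By \eqref{ve} and \eqref{tails}, the solutions form a manifold of dimension at most
\begin{align*}
&d+n(e+1)-\sum(n-q_j)+2(e-k+1)-me\\
&\qquad=d+n+2-2k-e(c-2)-\sum(n-q_j)\\
&\qquad\le d+n+2-2k-(r-1)(c-2)-\sum(n-q_j)\ =\ d-\kappa-1.
\end{align*}
This is negative, so $\Lambda$ does not exist. This proves ($*$).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{conv}]
Let $K=P\cup Q_S$. Since $n<m$, restriction of immersions from $V$ to $K$ is a fibration, by Smale--Hirsch theory. Also $K$ can be shrunk into its interior. Hence restriction gives a natural weak equivalence
$$\hofib_f\bigl(\U(K)\to\Imm(V)\bigr)\to G(\Int K).$$
By Theorem~\ref{disj}, the functor $G$ therefore satisfies the hypothesis of (T2) with $\rho=m-2$ and $a=2k-1-m$. So $G(V)\to T_rG(V)$ has connectivity
$$2k-1-m+(r+1)(c-2)=(r-k+1)(c-2)-p-1.$$

Next, let $U$ be a collar together with balls, and let $S$ be the set of their centers. Write $M^S$ for the space of maps $S\to M-\partial M$, and $C(S)\subset M^S$ for the maps without $k$-fold points. Evaluation $\Imm(V)\to M^S$ is a fibration, and the preimage of $C(S)$ is $\U(\partial V\cup S)$. So by (C), evaluation gives
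\begin{equation}\label{balls}
G(U)\simeq\hofib_{f|_S}\bigl(C(S)\to M^S\bigr).
\end{equation}

Let $k\ge3$ and $|S|=k+1$. We show that the corresponding cube is $(km-2)$-cartesian; for $M=\R^m$ compare \cite{AS}. Let $O_i\subset M^S$ consist of the maps that are nonconstant on $S$ minus its $i$-th point. The complement of $O_i$ is a closed submanifold of codimension $\ell=(k-1)m$. Any two of these complements meet in the diagonal $\Delta$, which has codimension $km$. For open $O\subset M^S$, write $\widetilde O$ for the homotopy fiber of the inclusion over $f|_S$. Vertices of the cube with fewer than $k$ balls are contractible. So the map to be estimated is
$$\widetilde{\textstyle\bigcap_iO_i}\to\prod\nolimits_i\widetilde O_i.$$

For $i\ge2$ put $O'=O_1\cap\dots\cap O_{i-1}$. Then $O'\cup O_i=M^S-\Delta$, and the inclusions of $O'\cap O_i$ in $O'$ and in $O_i$ are $(\ell-1)$-connected. By the Blakers--Massey theorem, the map from $O'\cap O_i$ to the homotopy pullback of $O'$ and $O_i$ over their union is $(2\ell-3)$-connected. Replacing the union by $M^S$ changes this pullback by a $(km-2)$-connected map. For $k\ge3$ we have $2\ell-3\ge km-2$. Thus $\widetilde{O'\cap O_i}\to\widetilde{O'}\times\widetilde O_i$ is $(km-2)$-connected, and induction on $i$ gives the estimate.

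By (T3), the map $T_{k+1}G(V)\to T_kG(V)$ has connectivity $km-2-(k+1)n=c-p-2$. By the first part, $G(V)\to T_{k+1}G(V)$ has connectivity $2c-p-5\ge c-p-2$. This proves the assertions about $G$.

By (T1), both $\Imm_k(V)$ and $T_r\Imm_k(V)$ map to $T_r\Imm(V)\simeq\Imm(V)$. Their homotopy fibers over any immersion are the spaces $G(V)$ and $T_rG(V)$ formed with that immersion in place of $f$. The assertions about $\Imm_k$ follow.
\end{proof}

In the next lemma boundaries are still allowed. The second half of its proof is a fiberwise form of the Pontryagin--Thom argument for maps in \cite{HQ}.

\begin{lem}\label{first}
If $b(f)=0$, then $T_kG(V)\ne\emptyset$.
\end{lem}

\begin{proof}
Consider the fibration over $\mathcal B$ whose fiber over $S$ is the space of paths in $M^S$ from $f|_S$ to a nonconstant map. Near infinity $f|_S$ is nonconstant, so the constant paths form a section there. Let $\Gamma$ be the functor of (T4). Let $\Gamma'\supset\Gamma$ be defined by the weaker condition that, near infinity, the paths consist of nonconstant maps. Shortening the paths by means of a cut-off function shows that $\Gamma\simeq\Gamma'$.

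A regular homotopy $f_t$ gives the section $S\mapsto(f_t|_S)_{t\in I}$. This defines a natural map $G\to\Gamma'$. It is an equivalence on $\cO_k$, by \eqref{balls} and (T4). Hence $T_kG(V)\simeq\Gamma(V)$ by (T1), and we must find a point of $\Gamma(V)$.

We may assume that $f$ is $k$-transversal. Let $\mathcal M\to\mathcal B$ be the bundle with fibers $M^S$, and let $\mathcal D\subset\mathcal M$ be the subbundle of constant maps. Its codimension is $\ell=(k-1)m\ge p+3$. The $k$-fold manifold is $N=\sigma^{-1}(\mathcal D)$, where $\sigma(S)=f|_S$. The space $E_k$ consists of the fiberwise paths from $\sigma$ to $\mathcal D$. Stably,
$$\xi=\bigoplus_S TM-\bigoplus_S TV-TM=\nu(\mathcal D,\mathcal M)-T\mathcal B,$$
and in these terms the normal structure of $N$ is induced by $d\sigma$.

Let $W^{p+1}$ be a null-bordism of $N$. Since $\dim\mathcal B=p+\ell$, general position gives a neat embedding $W\subset\mathcal B\times[0,1)$ of codimension $\ell$, with boundary $N\times0$. The ends of the paths lift $W$ to $\mathcal D$. The normal structure is a stable isomorphism between the normal bundle of $W$ and the pullback of $\nu(\mathcal D,\mathcal M)$. Since $\ell>p+1$, it is represented by an actual isomorphism extending $d\sigma$. We obtain a section of $\mathcal M$ on a closed tubular neighborhood $\mathcal N$ of $W$, which agrees with $\sigma$ at level $0$ and meets $\mathcal D$ exactly along $W$.

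Choose a compact submanifold $X\subset\mathcal B$ of codimension zero with $\mathcal N\subset\Int X\times I$. Put $X'=X\times0\cup\partial X\times I$, and use $\sigma$ on $X'$. The paths show that the resulting section on $X'\cup\mathcal N$ is homotopic to $\sigma$. So it extends to $X\times I$.

We deform the extension, keeping it fixed on $X'\cup\mathcal N$, so that it misses $\mathcal D$ outside $W$. The obstructions lie in the cohomology of $X\times I-\Int\mathcal N$ relative to the fixed part, in degree $i$ with local coefficients $\pi_i(M^k,M^k-\Delta)$. The coefficients vanish for $i<\ell$. As $\ell\ge3$, local systems extend over $X\times I$. By excision the groups are
$$H^i(X\times I,X'\cup\mathcal N)\cong H^{i-1}(X'\cup\mathcal N,X')\cong H^{i-1}(W,N),$$
which vanish for $i>p+2$. So there are no obstructions. We get a compactly supported homotopy from $\sigma$ to a section missing $\mathcal D$. It is a point of $\Gamma(V)$.
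\end{proof}

\begin{proof}[Proof of Theorem~\ref{real}]
Under \eqref{range}, the map $G(V)\to T_kG(V)$ is $0$-connected by Theorem~\ref{conv}. So by Lemma~\ref{first}, if $b(f)=0$ then $f$ is regularly homotopic to a $k$-immersion. This also holds with boundary, the homotopy being fixed near it. The converse follows from the invariance of $b(f)$.

Now let $(N,\gamma,\omega)$ be any representative of $b(f)$. We first create $N$, and then remove the other $k$-fold points. We may assume $p\ge0$. Note that
$$p+2\le c\le(k-1)c=n-p.$$
The map $\gamma$ gives a $k$-fold covering $\pi:\widetilde N\to N$, maps $a:\widetilde N\to V$ and $y:N\to M$, and a homotopy $H$ from $fa$ to $y\pi$. By general position, $a$ and $y$ are embeddings; we identify $\widetilde N$ and $N$ with their images. Put $\lambda=a^*\nu_f$. Let $\pi_*\lambda$ be the bundle over $N$ obtained by summing over the fibers of $\pi$. Then $\pi^*\pi_*\lambda=\mu\oplus\lambda$, where $\mu$ is the sum over the other $k-1$ points.

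The structure $\omega$ is a stable isomorphism $\nu_y\cong\pi_*\lambda$. Both ranks are $kc>p$, so it is represented by an actual isomorphism. Transport along $H$ now gives
$$T\widetilde N\oplus\nu_a\oplus\lambda=(fa)^*TM\cong(y\pi)^*TM=T\widetilde N\oplus\mu\oplus\lambda.$$
Since $\mu$ has rank $(k-1)c>p$, this isomorphism is homotopic to $1\oplus\iota\oplus1$ for some $\iota:\nu_a\cong\mu$. The composite $\nu_a\cong\mu\to\pi_*\lambda\cong\nu_y$ defines an immersion $g$ of a tubular neighborhood of $\widetilde N$ into one of $N$. In each fiber of $\pi_*\lambda$, its sheets are the $k$ subspaces on which one of the components vanishes. So $g$ is $k$-transversal, with $k$-fold manifold $N$.

The homotopy of isomorphisms gives a path of monomorphisms $TV|_{\widetilde N}\to TM$ from $df$ to $dg$. This path covers $H$ and induces the identity on the normal bundle $\lambda$. By Smale--Hirsch theory it is realized, up to homotopy with fixed ends, by a regular homotopy near $\widetilde N$, and this regular homotopy extends to $V$. Let $f_1$ be the resulting immersion, made generic away from a neighborhood of $\widetilde N$. Since $n+p<m$, we have $f_1^{-1}(N)=\widetilde N$. So the $k$-fold manifold of $f_1$ is a disjoint union $N\sqcup N'$. Under the identification given by the regular homotopy, the structure on $N$ is $(\gamma,\omega)$ by construction. Since $b(f_1)=b(f)$, the manifold $N'$ bounds.

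A null-bordism of $N'$ has dimension $p+1$, and we have $2p+1<n$ and $2p+2<m$. By general position, its points in $V$ avoid $\widetilde N$ and its paths in $M$ avoid $N$. Delete a small open tubular neighborhood of $N$ from $M$, and its preimage from $V$. What remains of $f_1$ is a neat immersion with no $k$-fold points on the boundary, and its class $b$ is zero. By the first paragraph, its $k$-fold points can be removed by a regular homotopy fixed near the boundary. Restoring the deleted neighborhoods gives a $k$-transversal immersion whose $k$-fold manifold is $N$.
\end{proof}

\end{document}
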